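\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{example}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\gre}{\epsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\IG}{\operatorname{IG}}
\newcommand{\OG}{\operatorname{OG}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Grass}{\operatorname{Grass}}

\begin{document}
\parskip=4pt

\title[Multiplicities and tangent cones]{Multiplicities and tangent cones of Schubert varieties beyond the cominuscule case}
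\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the multiplicity of every Schubert variety, at every point, in every symplectic and orthogonal Grassmannian, two-step flag variety, and adjoint variety. The formula is a sum of nonnegative terms, is uniform in the root system, and contains the known formula for cominuscule flag varieties. A recursive version gives the multiplicity of any Schubert variety of type $A$ at any $4321$-avoiding permutation. All these multiplicities are independent of the characteristic. We also show that the good behavior of cominuscule Hilbert series does not extend to these points. There are Schubert varieties in $\GL_8/B$, $\GL_{10}/B$ and $\GL_{12}/B$ with, respectively, a nonreduced tangent cone, a tangent cone which is not Cohen--Macaulay, and an $h$-polynomial with negative coefficients. This disproves conjectures of Li and Yong. Finally, the regularity of tangent cones of Schubert varieties in $\GL_n/B$ is not bounded by any polynomial in $n$.
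\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper uses equivariant intersection theory to compute multiplicities of Schubert varieties at fixed points where the torus does not supply a dilation. Let $G$ be a reductive group, with maximal torus $T$, opposite Borel subgroups $B$ and $B^-$, and Weyl group $W$. Let $X^w$ be a Schubert variety in $G/P$, and let $v$ be a $T$-fixed point. If $G/P$ is cominuscule, then a one-parameter subgroup of $T$ acts by scalars on a neighborhood of $v$. The variety $X^w$ is then locally its own tangent cone, and its multiplicity and Hilbert series are specializations of the restrictions of its equivariant classes to $v$. This was carried out by Ikeda and Naruse \cite{IN09} and by Graham and Kreiman \cite{GK15}. In particular, the multiplicity is the number of reduced subwords for $w$ in a reduced word for $v$ \cite[Section 2.4]{GK15}, which in the classical types is a number of excited Young diagrams. The method does not apply to the Grassmannians of isotropic subspaces of intermediate dimension.

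Our main result, Theorem \ref{t.main}, is a multiplicity formula which holds in all Grassmannians of classical type, and more generally whenever a dominant coweight $\xi$ takes only the values $1$ and $2$ on the inversions of $v$. There is no condition on $w$. The formula reads
\[
\mult(X^w,v)=\sum_{u\le x}E(u,x)\,g_u(\xi).
\]
Here $x$ is the part of $v$ lying in the Weyl group of the roots on which $\xi$ is even, and $E(u,x)$ counts reduced subwords. The $g_u$ are polynomials in the simple roots with nonnegative coefficients, obtained by divided differences from the restrictions of the class of $X^w$. Theorem \ref{t.recursion} is a version for coweights which need not be dominant; in type $A$ it applies to all $4321$-avoiding permutations $v$. It follows that all these multiplicities are independent of the characteristic, which answers a question of Li and Yong \cite{LY12} for these points.

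The tangent cones in the cominuscule case are reduced and Cohen--Macaulay, so the numerator $h(t)$ of the Hilbert series has nonnegative coefficients. Li and Yong conjectured that for all Schubert varieties of type $A$ the tangent cones have reduced Gr\"obner degenerations \cite{LY12} and are Cohen--Macaulay, with $h(t)$ nonnegative and coefficientwise semicontinuous \cite{LY11}. These conjectures, and further ones on regularity, hold in the covexillary case; see \cite{Yon22}. We show that they are false in general, already at points covered by Theorem \ref{t.main}. Theorem \ref{t.hilbert} gives $h(t)$ in closed form for an infinite family of counterexamples. Theorem \ref{t.degree} gives tangent cones in $\GL_n/B$ which require equations of degree superpolynomial in $n$.

Multiplicities on Grassmannians and minuscule flag varieties go back to Lakshmibai and Weyman \cite{LW90}. Outside the cominuscule setting, the closest earlier results are of two kinds. The first restricts $w$. Li and Yong \cite{LY12} treated covexillary Schubert varieties of type $A$, and Anderson, Ikeda, Jeon and Kawago \cite{AIJK} treated their analogues in the other classical types, by identifying the singularities with those of ordinary or maximal isotropic Grassmannians. The second assumes that the torus acts by a dilation on a slice, or on its tangent space. This covers the $321$-avoiding permutations $v$ (Knutson, and Woo and Yong; see \cite[Section 5]{WY12}) and the cominuscule points of Graham and Kreiman \cite{GK21}. Brion and Polo \cite{BP99} determined certain generic singularities. To our knowledge, no formula was known for all Schubert varieties in the non-maximal isotropic Grassmannians or in two-step flag varieties.

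Our method is to view the tangent cone at $v$ as an open part of the normal cone along a smaller flag variety $S\subset G/B$. Scaling the normal directions supplies the missing dilation. The class of the normal cone depends on one new equivariant parameter, and a degree bound at each fixed point of $S$ determines this dependence. The subvarieties $S$ are of the kind used for the pattern map \cite{BB03}, \cite{AS17}. Determining an equivariant class by degree bounds on its restrictions is familiar from the theory of stable envelopes \cite{MO19}.

We do not obtain a multiplicity formula at all points of all flag varieties, nor a general Hilbert series formula at the points we treat. Also, although the terms of our formula are explicit and nonnegative, we do not give a rule which counts $g_u(\xi)$ without cancellation.

The paper is arranged as follows. Section \ref{s.background} recalls multidegrees and the restriction formula for Schubert classes. Section \ref{s.level} states and proves the multiplicity formulas. Section \ref{s.grass} applies them to Grassmannians and adjoint varieties. Section \ref{s.typeA} concerns $\GL_n/B$ and contains the counterexamples, whose proofs do not depend on Section \ref{s.level}. The ground field $\Bbbk$ is algebraically closed and of any characteristic, except in Sections \ref{ss.hilbert} and \ref{ss.degree}, where it is $\C$.

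\section{Equivariant classes, tangent cones and multiplicities}\label{s.background}

\subsection{Multidegrees and tangent cones}\label{ss.multidegree}

Let $Y$ be a variety, and let $\mathfrak m$ be the maximal ideal of a point $p\in Y$. The \textbf{$h$-polynomial} of $Y$ at $p$ is defined by
\[
\sum_{i\ge0}\dim(\mathfrak m^i/\mathfrak m^{i+1})\,t^i=\frac{h(t)}{(1-t)^{\dim Y}},
\]
and $\mult(Y,p)=h(1)$. If $p\notin Y$ we put $\mult(Y,p)=0$.

Let $I\subset\Bbbk[z_1,\dots,z_m]$ be an ideal, and choose a subset of the variables. The \textbf{initial ideal} of $I$ for this subset is spanned by the parts of lowest degree, in the chosen variables, of the elements of $I$. It defines the normal cone of $V(I)$ along the subscheme where these variables vanish. If all the variables are chosen, it defines the tangent cone at the origin.

Suppose that a torus acts on $\Bbbk^m$ with weights $\lambda_1,\dots,\lambda_m$ lying in an open half-space, and that $I$ is homogeneous for the grading $\deg z_i=\lambda_i$. The \textbf{multidegree} $\cC(I)$ is the equivariant class of $V(I)$; it is a polynomial in the characters of the torus. We use the following standard properties \cite[Chapter 8]{MS05}.
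\begin{itemize}
\item[(M1)] $\cC(I)$ is a nonnegative integer combination of products $\prod_{i\in J}\lambda_i$, where $J$ runs over the subsets of $\{1,\dots,m\}$ of size $\operatorname{codim}I$.
\item[(M2)] An initial ideal of $I$ has the same multidegree as $I$. Restricting to a subtorus specializes the multidegree.
\item[(M3)] If a linear functional $\eta$ takes the value $1$ on every $\lambda_i$, then $V(I)$ is a cone of degree $\cC(I)(\eta)$.
\end{itemize}

\subsection{Equivariant classes of Schubert varieties}\label{ss.schubert}

Let $\Phi\supset\Phi^+$ be the roots and positive roots of $G$, and let $\cA$ be the symmetric algebra over $\Q$ of the character group of $T$. By a \textbf{coweight} we mean a $\Q$-valued linear functional $\xi$ on this group, so that $f(\xi)$ is defined for $f\in\cA$. From now on $X^w=\overline{B^-wB/B}\subset G/B$, and we write $v$ for the point $vB$. The map $G/B\to G/P$ is smooth. Hence, for $v$ and $w$ in the set $W^P$ of minimal coset representatives, $\mult(X^w,v)$ is also the multiplicity at $vP$ of the Schubert variety in $G/P$ indexed by $w$. Every point of $G/P$ is a $B^-$-translate of some $vP$.

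The inversion set of $v\in W$ is $N(v)=\{\beta\in\Phi^+\mid v\beta<0\}$. Let $v=s_{\alpha_1}\cdots s_{\alpha_l}$ be a reduced word, and put $\beta_j=s_{\alpha_l}\cdots s_{\alpha_{j+1}}(\alpha_j)$. Then $N(v)=\{\beta_1,\dots,\beta_l\}$. Define
\begin{equation}\label{e.billey}
b(w,v)=\sum_J\ \prod_{j\in J}\beta_j\ \in\cA,
\end{equation}
where $J$ runs over the sets of positions at which the word for $v$ contains a reduced word for $w$. The formula of Andersen--Jantzen--Soergel \cite{AJS94} and Billey \cite{Bil99} says that the restriction $i_v^*[X^w]$ is obtained from \eqref{e.billey} by replacing each $\beta_j$ by $-v\beta_j$. Applied to the reversed word, it gives
\begin{equation}\label{e.inverse}
b(w,v)=i_{v^{-1}}^*[X^{w^{-1}}].
\end{equation}
We work in equivariant Chow rings with rational coefficients, where these facts hold in every characteristic (see \cite{Bri97}).

For an equivariant class $\kappa$ defined near $v$, let $\kappa(v)$ be the image of $i_v^*\kappa$ under the automorphism $\lambda\mapsto-v^{-1}\lambda$ of $\cA$. Thus $[X^w](v)=b(w,v)$.

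Let $\mathsf u_\beta$ parametrize the root subgroup of $\beta$. The map
\begin{equation}\label{e.chart}
(z_\beta)_{\beta\in\Phi^+}\longmapsto \dot v\prod_{\beta\notin N(v)}\mathsf u_{-\beta}(z_\beta)\prod_{\beta\in N(v)}\mathsf u_{-\beta}(z_\beta)\,B
\end{equation}
is a chart centered at $v$, in which the $z_\beta$-axis has weight $-v\beta$. Conjugation by $\dot v$ takes the first product into $B^-$. So in this chart $X^w$ is the product of an affine space and a variety $\cN_{w,v}$, defined by an ideal
\[
I_{w,v}\subset\Bbbk[z_\beta\mid\beta\in N(v)]
\]
(cf.~\cite[Lemma A.4]{KL79}). The varieties $X^w$ and $\cN_{w,v}$ have the same $h$-polynomial at $v$. The ideal $I_{w,v}$ is homogeneous for $\deg z_\beta=\beta$, and its multidegree is $b(w,v)$.

\section{Multiplicities at points of level two}\label{s.level}

\subsection{The subgroup of even roots}\label{ss.even}

Fix a coweight $\xi$ which takes integer values on the roots. We call $\beta(\xi)$ the \textbf{level} of $\beta$, and call $\beta$ even or odd according to the parity of its level.

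\begin{Def}
An element $v\in W$ has \textbf{level two} with respect to $\xi$ if every root in $N(v)$ has level $1$ or $2$.
\end{Def}

The even roots form a closed subsystem $\Phi_L$ of $\Phi$. Let $L\supset T$ be the connected reductive subgroup with these roots, and let $W_L$ be its Weyl group. Put $B_L=B\cap L$, $B_L^-=B^-\cap L$ and $\Phi_L^+=\Phi_L\cap\Phi^+$. Simple reflections, lengths and the Bruhat order in $W_L$ always refer to $\Phi_L^+$. We write $N_L(y)$, $X_L^u$ and $b_L(u,y)$ for the analogues in $L$ of $N(v)$, $X^w$ and $b(w,v)$.

Fix $v,w\in W$. Since $\Phi_L\cap v^{-1}\Phi^+$ is a positive system in $\Phi_L$, there is a unique factorization
\[
v=v_0x,\qquad x\in W_L,\quad v_0\Phi_L^+\subset\Phi^+ .
\]
For every $y\in W_L$, the even roots in $N(v_0y)$ are exactly the elements of $N_L(y)$. Define elements $g_u$, $u\in W_L$, of the fraction field of $\cA$ by the triangular system
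\begin{equation}\label{e.g}
b(w,v_0y)=\sum_{u\le y}b_L(u,y)\,g_u\qquad(y\in W_L).
\end{equation}

The system is solved by divided differences, as in \cite{KK86}. Let $F$ be the function $y\mapsto b(w,v_0y)$ on $W_L$. If $\sigma$ is a simple reflection of $W_L$ with simple root $\gamma$, define an operator on functions by
\[
(\partial_\sigma F')(y)=\frac{F'(\sigma y)-F'(y)}{y^{-1}\gamma}.
\]

\begin{Prop}\label{p.g}
\begin{itemize}
\item[(i)] Let $\sigma_1,\dots,\sigma_k$ be simple reflections of $W_L$. Then $(\partial_{\sigma_k}\cdots\partial_{\sigma_1}F)(1)$ equals $g_u$ if $\sigma_1\cdots\sigma_k$ is a reduced word for $u$, and equals $0$ if the word is not reduced.
\item[(ii)] Each $g_u$ is a polynomial in the simple roots of $G$ with nonnegative integer coefficients.
\end{itemize}
\end{Prop}

\begin{proof}
(i) Suppose $\sigma y>y$. By \eqref{e.billey}, $b_L(u,\sigma y)-b_L(u,y)$ equals $(y^{-1}\gamma)\,b_L(\sigma u,y)$ if $\sigma u<u$, and equals $0$ otherwise. Moreover $\partial_\sigma F'$ always takes the same value at $y$ and $\sigma y$. Hence $\partial_\sigma b_L(u,\cdot)$ is $b_L(\sigma u,\cdot)$ if $\sigma u<u$, and $0$ otherwise. Now apply the operators to \eqref{e.g}, and use that $b_L(u,1)$ is $1$ for $u=1$ and $0$ for $u\ne1$.

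(ii) The statement concerns only the root system, so we may work over $\C$. Since $v_0B_Lv_0^{-1}\subset B$, there is a $T$-equivariant embedding $\iota:L/B_L\to G/B$ given by $\ell B_L\mapsto\ell v_0^{-1}B$. By \eqref{e.inverse}, the system \eqref{e.g} says that
\[
\iota^*[X^{w^{-1}}]=\sum_ug_u\,[X_L^{u^{-1}}].
\]
The classes of the $B$-stable and $B^-$-stable Schubert varieties are dual bases. So $g_u$ is the coefficient of $[\overline{Bw^{-1}B/B}]$ in the class of $\iota(\overline{B_Lu^{-1}B_L/B_L})$. By Graham's theorem \cite[Theorem 3.2]{Gra01}, the class of any $T$-stable subvariety of $G/B$ is a combination of classes of $B$-stable subvarieties, whose coefficients are polynomials in the positive roots with nonnegative integer coefficients.
\end{proof}

\subsection{The multiplicity formulas}\label{ss.formulas}

Suppose that $v$ has level two. Fix a reduced word $x=\sigma_1\cdots\sigma_k$ in $W_L$, and let $E(u,x)$ be the number of its subwords which are reduced words for $u$. Every root in $N_L(x)$ has level $2$, so
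\begin{equation}\label{e.E}
E(u,x)=b_L(u,x)(\xi/2).
\end{equation}

\begin{Thm}\label{t.main}
Let $\xi$ be dominant, and let $v$ have level two with respect to $\xi$. Then for every $w\in W$,
\begin{equation}\label{e.main}
\mult(X^w,v)=\sum_{u\le x}E(u,x)\,g_u(\xi),
\end{equation}
and each term is a nonnegative integer. Equivalently, $\mult(X^w,v)$ is the value at $\xi$ of the polynomial
\[
\bigl((1+\partial_{\sigma_k})\cdots(1+\partial_{\sigma_1})F\bigr)(1).
\]
\end{Thm}

\begin{Rem}
Suppose that $G/P$ is cominuscule, $\xi$ is the fundamental coweight of $P$, and $v\in W^P$. Then every root in $N(v)$ has level $1$, so $x=1$ and \eqref{e.main} becomes $\mult(X^w,v)=b(w,v)(\xi)$. This is the subword count of \cite[Section 2.4]{GK15}. In general, $b(w,v)(\xi)$ is the sum \eqref{e.main} with the term of $u$ multiplied by $2^{l(u)}$, where $l(u)$ is the length in $W_L$.
\end{Rem}

We deduce Theorem \ref{t.main} from a more general statement.

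\begin{Def}\label{d.admissible}
The pair $(v,\xi)$ is \textbf{admissible} if $v$ has level two and, for each $y\le x$, there is a coweight $\xi_y$ such that $\beta(\xi_y)=1$ for every odd root $\beta\in N(v_0y)$.
\end{Def}

Given such coweights, let $\hbar$ be a new variable. Let $\phi_y$ be the automorphism of $\cA[\hbar]$ which fixes $\hbar$ and sends each character $\lambda$ to $\lambda+\lambda(\xi_y)\hbar$. A rational function $f$ of $\hbar$, with coefficients in the fraction field of $\cA$, has an expansion in descending powers of $\hbar$. Let $[f]_+$ be the sum of the terms with strictly positive exponent.

\begin{Thm}\label{t.recursion}
Let $(v,\xi)$ be admissible, and let $w\in W$. Define $f_y$ for $y\le x$ recursively by
\begin{equation}\label{e.recursion}
\phi_y^{-1}(f_y)=g_y-\Biggl[\phi_y^{-1}\Biggl(\sum_{u<y}\frac{b_L(u,y)}{b_L(y,y)}\,f_u\Biggr)\Biggr]_+ .
\end{equation}
Then $f_y\in\cA[\hbar]$, and
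\[
\mult(X^w,v)=\sum_{u\le x}E(u,x)\,f_u(\xi/2,\,1/2),
\]
where the second argument is the value of $\hbar$.
\end{Thm}

The formulas involve only the root system. This gives the following.

\begin{Cor}\label{c.char}
Under the hypotheses of either theorem, $\mult(X^w,v)$ does not depend on the characteristic of $\Bbbk$.
\end{Cor}

\subsubsection{Proof of Theorem \ref{t.recursion}}

Let $S=v_0LB/B\subset G/B$. This is a smooth closed $T$-stable subvariety isomorphic to $L/B_L$, with fixed points $v_0y$, $y\in W_L$. The Bruhat decomposition of $L$ gives $L\cap B^-B=B_L^-B_L$. Hence, in the chart \eqref{e.chart} centered at $v_0y$, the variety $S$ is defined by the vanishing of the $z_\beta$ with $\beta$ odd.

\begin{Lem}\label{l.expand}
For every $\kappa\in A_T^*(S)[\hbar]$ there are $f_u\in\cA[\hbar]$ such that $\kappa(v_0y)=\sum_{u\le y}b_L(u,y)f_u$ for all $y\in W_L$.
\end{Lem}

\begin{proof}
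The classes $\kappa_u=[v_0X_L^u]$ form a basis of $A_T^*(S)[\hbar]$ over $\cA[\hbar]$, and $\kappa_u(v_0y)=b_L(u,y)$. The line bundle $G\times^B\Bbbk_{-\lambda}$ has weight $-v'\lambda$ at $v'\in W$. Taking polynomials in $\hbar$ and the Chern classes of these bundles, we find for each $f\in\cA[\hbar]$ a class $c_f$ with $c_f(v_0y)=f$ for all $y$.

List $W_L$ in an order refining the Bruhat order, and let $u$ be the first element with $\kappa(v_0u)\ne0$. By triangularity, no earlier $\kappa_{u'}$ occurs in the expansion of $\kappa$ in the basis. So $\kappa(v_0u)=b_L(u,u)f_u$ for some $f_u\in\cA[\hbar]$. The class $\kappa-c_{f_u}\kappa_u$ vanishes at $v_0u$ and at all earlier points. The lemma follows by induction.
\end{proof}

For $y\in W_L$, let $J_y$ be the initial ideal of $I_{w,v_0y}$ for the set of odd variables. It is homogeneous for the grading
\begin{equation}\label{e.grading}
\deg z_\beta=\beta\quad(\beta\text{ even}),\qquad \deg z_\beta=\beta+\hbar\quad(\beta\text{ odd}).
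\end{equation}
Let $\Gamma(y)\in\cA[\hbar]$ be its multidegree.

\begin{Prop}\label{p.gamma}
\begin{itemize}
\item[(i)] There are $f_u\in\cA[\hbar]$ with $\Gamma(y)=\sum_{u\le y}b_L(u,y)f_u$ for all $y\in W_L$. They satisfy $f_u|_{\hbar=0}=g_u$.
\item[(ii)] $\mult(X^w,v)=\Gamma(x)(\xi/2,\,1/2)$.
\item[(iii)] For $y\le x$, we have $\deg_\hbar\phi_y^{-1}\Gamma(y)\le\deg_\hbar\phi_y^{-1}b_L(y,y)$.
\end{itemize}
\end{Prop}

\begin{proof}
(i) The normal cone of $X^w$ along $X^w\cap S$ is a closed subscheme of the normal bundle of $S$ in $G/B$. It is empty or of pure dimension $\dim X^w$ \cite[B.6.6]{Ful84}. It is stable under $T\times\mathbb G_m$, where $\mathbb G_m$ scales the fibers with weight $\hbar$. The equivariant Chow ring of the normal bundle is $A_T^*(S)[\hbar]$, so the cone has a class $\kappa$ in this ring. In the chart centered at $v_0y$ the cone is defined by $J_y$. Therefore $\kappa(v_0y)=\Gamma(y)$, and Lemma \ref{l.expand} gives the $f_u$. By (M2), $\Gamma(y)|_{\hbar=0}=b(w,v_0y)$. So the $f_u|_{\hbar=0}$ solve \eqref{e.g}.

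(ii) The ideal $I_{w,v}$ is homogeneous for the grading by level. A monomial with $p$ odd and $q$ even factors has level $p+2q$ and degree $p+q$. Among monomials of a fixed level, those of lowest degree are thus those with the smallest $p$. Hence $J_x$ is the ideal of the tangent cone of $\cN_{w,v}$. For $\beta\in N(v)$, the degrees \eqref{e.grading} all take the value $1$ at $(\xi/2,1/2)$. Now apply (M3).

(iii) If $\beta\in N(v_0y)$ is odd, then $\phi_y^{-1}(\beta+\hbar)=\beta$. If it is even, then $\phi_y^{-1}(\beta)=\beta-\beta(\xi_y)\hbar$. By (M1), the $\hbar$-degree of $\phi_y^{-1}\Gamma(y)$ is at most the number of $\beta\in N_L(y)$ with $\beta(\xi_y)\ne0$. This number is exactly the $\hbar$-degree of $\phi_y^{-1}b_L(y,y)$, because $b_L(y,y)=\prod_{\beta\in N_L(y)}\beta$.
\end{proof}

We check that the $f_y$ of Proposition \ref{p.gamma}(i) satisfy \eqref{e.recursion}. We have
\[
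f_y=\frac{\Gamma(y)}{b_L(y,y)}-\sum_{u<y}\frac{b_L(u,y)}{b_L(y,y)}\,f_u .
\]
Apply $\phi_y^{-1}$. The left side becomes a polynomial in $\hbar$ with constant term $g_y$. By Proposition \ref{p.gamma}(iii), the first term on the right contributes no positive power of $\hbar$. This proves \eqref{e.recursion}. The formula for the multiplicity follows from Proposition \ref{p.gamma}(ii) and \eqref{e.E}. \qed

\subsubsection{Proof of Theorem \ref{t.main}}

We first show that $(v,\xi)$ is admissible, with $\xi_y=\xi$ for all $y\le x$. Let $\mathfrak a$ be the sum of the root spaces of level at least $3$. Since $\xi$ is dominant, $\mathfrak a$ is $B$-stable. Hence
\[
\Omega=\{gB\mid \operatorname{Ad}(g)\mathfrak a\cap\operatorname{Lie}B^-=0\}
\]
is a well defined $B^-$-stable open subset of $G/B$. A fixed point lies in $\Omega$ exactly when it has no inversion of level at least $3$; in particular $v\in\Omega$. Let $y\le x$. Since $v_0B_L^-v_0^{-1}\subset B^-$, the point $v$ lies in the closure of the $B^-$-orbit of $v_0y$. So $v_0y\in\Omega$, and every odd root in $N(v_0y)$ has level $1$.

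All the $\phi_y$ are now equal to one automorphism $\phi$. We claim that $f_y=\phi(g_y)$. Suppose this holds for all $u<y$, so that $\phi^{-1}(f_u)$ is free of $\hbar$. By \eqref{e.billey}, $b_L(u,y)$ is a sum of subproducts of the product $b_L(y,y)$. So $\phi^{-1}\bigl(b_L(u,y)/b_L(y,y)\bigr)$ has degree at most $0$ in $\hbar$, and the bracket in \eqref{e.recursion} vanishes. This proves the claim.

For a character $\lambda$, the value of $\phi(\lambda)$ at $(\xi/2,1/2)$ is $\lambda(\xi)$. Hence $f_u(\xi/2,1/2)=g_u(\xi)$, which gives \eqref{e.main}. The remaining assertions follow from Proposition \ref{p.g}. \qed

\section{Applications to Grassmannians and adjoint varieties}\label{s.grass}

Let $G$ have an irreducible root system with highest root $\theta$, and let $P\supset B$ be a parabolic subgroup. Let $\xi$ take the value $0$ on the simple roots of the Levi subgroup of $P$, and $1$ on the other simple roots. If $v\in W^P$, then every root in $N(v)$ has level between $1$ and $\theta(\xi)$. We obtain the following.

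\begin{Cor}\label{c.depth}
If $\theta(\xi)\le2$, then \eqref{e.main} gives the multiplicity of every Schubert variety of $G/P$ at every point.
\end{Cor}

The hypothesis holds for every maximal parabolic subgroup of a classical group. In Bourbaki's numbering it also holds for $E_6/P_i$ with $i\ne4$, for $E_7/P_i$ with $i=1,2,6,7$, for $E_8/P_1$ and $E_8/P_8$, for $F_4/P_1$ and $F_4/P_4$, and for $G_2/P_2$.

\subsection{Isotropic Grassmannians and two-step flag varieties}

Let $\IG(k,2n)$ and $\OG(k,N)$ be the Grassmannians of isotropic $k$-planes for a symplectic and an orthogonal form, and let $\Fl(a,b;n)$ be a two-step flag variety. The quadrics $\OG(1,N)$ are cominuscule, so we take $k\ge2$ in the orthogonal cases. The simple roots of $\Phi_L^+$ are the simple roots of level $0$, together with one root $\gamma$ of level $2$.
\[
\begin{array}{l|l|l|l}
G/P&\xi&\Phi_L&\gamma\\ \hline
\IG(k,2n)&(1^k,0^{n-k})&C_k\times C_{n-k}&2\gre_k\\
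\OG(k,2n+1)&(1^k,0^{n-k})&D_k\times B_{n-k}&\gre_{k-1}+\gre_k\\
\OG(k,2n)&(1^k,0^{n-k})&D_k\times D_{n-k}&\gre_{k-1}+\gre_k\\
\Fl(a,b;n)&(1^a,0^{b-a},(-1)^{n-b})&A_{a+n-b-1}\times A_{b-a-1}&\gre_a-\gre_{b+1}
\end{array}
\]
All roots in $N_L(x)$ have level $2$. So $x$ lies in the first factor of $W_L$, and it indexes a fixed point of $\IG(k,2k)$, $\OG(k,2k)$ or $\Grass(a,a+n-b)$. It therefore corresponds to a shifted or ordinary Young diagram. Fill this diagram with simple reflections as in \cite{IN09} and \cite[Sections 4 and 5]{GK15}, so that its reading word is a reduced word for $x$. Then \eqref{e.main} becomes
\[
\mult(X^w,v)=\sum_{C}g_{u(C)}(\xi).
\]
Here $C$ runs over the sets of boxes whose reading word is reduced, and $u(C)$ is the product of that word. When $u$ itself corresponds to a diagram, the sets with $u(C)=u$ are its reduced excited Young diagrams.

\begin{example}
In $\IG(2,6)$ we have $\xi=(1,1,0)$ and $s_\gamma=s_2s_3s_2$. Let $w=s_3s_2$, and let $v=s_\gamma s_1s_\gamma$ be the longest element of $W^P$. Then $v_0=1$ and $x=v$. From \eqref{e.billey}, $F(1)=F(s_1)=0$ and
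\[
F(s_\gamma)=F(s_1s_\gamma)=2\gre_2(\gre_2-\gre_3),\qquad F(s_\gamma s_1)=2\gre_1(\gre_1-\gre_3).
\]
The nonzero $g_u$ with $u\le x$ are $g_{s_\gamma}=\gre_2-\gre_3$ and $g_{s_\gamma s_1}=1$. Since $E(s_\gamma,x)=2$ and $E(s_\gamma s_1,x)=1$, the multiplicity is $3$. The direct specialization $b(w,v)(\xi)$ is $8$.
\end{example}

\subsection{Adjoint varieties}

The adjoint variety is the $G/P$ for which the roots of the Levi subgroup are those orthogonal to $\theta$. Here the formula reduces to counting subwords.

\begin{Cor}
Let $G/P$ be an adjoint variety, and let $v,w\in W^P$. Among the sets $J$ in \eqref{e.billey}, let $n_1$ be the number which contain a position $j$ with $\beta_j=\theta$, and let $n_0$ be the number of the others. If $\theta\notin N(v)$, then $\mult(X^w,v)=n_0$. If $\theta\in N(v)$, then
\[
\mult(X^w,v)=n_1+\tfrac12(n_0+n'),
\]
where $n'$ is the number of reduced subwords for $w$ in a reduced word for $vs_\theta$.
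\end{Cor}

\begin{proof}
Apply Theorem \ref{t.main} with $\xi=\theta^\vee$. All levels are at most $2$, and $\theta$ is the only root of level $2$. So $b(w,v)(\xi)=n_0+2n_1$. If $\theta\notin N(v)$, then $x=1$ and we are done. Otherwise $x=s_\theta$ is a simple reflection of $W_L$, and $v_0=vs_\theta$ has only inversions of level $1$. Then $g_1(\xi)=b(w,v_0)(\xi)=n'$, and $g_x=(b(w,v)-b(w,v_0))/\theta$.
\end{proof}

\section{Applications to the flag variety of type $A$}\label{s.typeA}

Let $G=\GL_n$, with $B$ upper triangular. The roots in $N(v)$ are the $\gre_i-\gre_j$ with $i<j$ and $v(i)>v(j)$, and we call such a pair $(i,j)$ an inversion. The papers \cite{LY11}, \cite{LY12}, \cite{WY12} and \cite{Yon22} use $B$-stable Schubert varieties, so their permutations are ours multiplied on the left by the longest element.

\subsection{Permutations avoiding $4321$}

Suppose that $v$ has no decreasing subsequence of length $4$. Let $M$ be the set of positions $j$ which are the middle of a decreasing subsequence of length $3$. Define $\xi=(\xi^1,\dots,\xi^n)$ as follows: $\xi^j=0$ if $j\in M$; $\xi^j=1$ if $v(j)$ is a left-to-right maximum; and $\xi^j=-1$ otherwise.

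\begin{Prop}
The pair $(v,\xi)$ is admissible. Hence Theorem \ref{t.recursion} and Corollary \ref{c.char} apply to every Schubert variety at $v$.
\end{Prop}

\begin{proof}
An inversion with both positions in $M$ would extend to a decreasing subsequence of length $4$. So $v$ is increasing on $M$. Let $(i,j)$ be an inversion. Then $v(j)$ is not a left-to-right maximum, so $\xi^j\le0$. Either $v(i)$ is a left-to-right maximum or $i\in M$, so $\xi^i\ge0$. The two values are not both $0$. Thus $v$ has level two.

The group $W_L$ is the stabilizer of $M$, and the odd roots are those with exactly one index in $M$. Since $v$ is increasing on $M$, the element $x$ fixes $M$ pointwise, and so does each $y\le x$. Hence $v_0y$ is increasing on $M$. Consequently, for $i\notin M$, the permutation $v_0y$ cannot have inversions $(j',i)$ and $(i,j)$ with both $j',j\in M$. Let $\xi_y^i=1$ if $v_0y$ has an inversion $(i,j)$ with $j\in M$; let $\xi_y^i=-1$ if it has an inversion $(j',i)$ with $j'\in M$; and let $\xi_y^i=0$ otherwise. Then $\xi_y$ satisfies Definition \ref{d.admissible}.
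\end{proof}

\subsection{Hilbert series at points of level two}\label{ss.hilbert}

From now on $\Bbbk=\C$. For $n>2r$, let
\[
v_{r,n}=(n-r+1,\dots,n,\ r+1,\dots,n-r,\ 1,\dots,r)
\]
in one-line notation. It has level two with respect to the dominant coweight $(1^r,0^{n-2r},(-1)^r)$.

\begin{Thm}\label{t.hilbert}
Let $m\ge1$ and $n=2m+6$. Let $w=s_1s_3s_5\cdots s_{n-1}$ and $v=v_{2,n}$. The tangent cone of $X^w$ at $v$ is not reduced, and its $h$-polynomial is
\begin{multline*}
h(t)=(1+t)^{m-1}\bigl((1+t^2)^{m+1}+2t\bigr)\\
+t^3(1-t)^m(1+t)^{2m-2}\bigl((m-1)(1+t^2)^m+1\bigr).
\end{multline*}
In particular $\mult(X^w,v)=4^m+2^m$, and for $m\ge2$ the leading term of $h(t)$ is $(-1)^m(m-1)\,t^{5m+1}$.
\end{Thm}

\begin{example}\label{ex.h}
For $n=10$,
\[
h(t)=1+3t+5t^2+5t^3+3t^4+t^5+t^6+t^{11}.
\]
For $n=12$,
\begin{multline*}
h(t)=1+4t+9t^2+13t^3+13t^4+9t^5+7t^6+5t^7\\+2t^8+t^9+6t^{11}+6t^{12}-2t^{15}-2t^{16}.
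\end{multline*}
\end{example}

The next corollary disproves the conjecture of \cite{LY12} on reduced degenerations, and the conjectures of \cite{LY11} recorded as Conjectures 5.1--5.3 in \cite{Yon22}.

\begin{Cor}
Let $v$ and $w$ be as in Theorem \ref{t.hilbert}.
\begin{itemize}
\item[(i)] For $n=8$, the tangent cone has no reduced Gr\"obner degeneration.
\item[(ii)] For $n=10$, the tangent cone is not Cohen--Macaulay.
\item[(iii)] For $n=12$, $h(t)$ has negative coefficients, the coefficients of the $h$-polynomial are not upper semicontinuous on $X^w$, and $\deg h>(l(v)-l(w)-1)/2$.
\end{itemize}
\end{Cor}

\begin{proof}
(i) An ideal with a radical initial ideal is radical. (ii) The $h$-polynomial of a Cohen--Macaulay standard graded ring is the Hilbert series of an Artinian standard graded ring, so its coefficients have no internal zeros. (iii) The $h$-polynomial at the smooth point $w$ is $1$, so semicontinuity would imply nonnegativity. Finally, $l(v)-l(w)=36-6$.
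\end{proof}

\begin{Rem}
Theorem \ref{t.main} gives the multiplicity independently. Let $\sigma_1,\sigma_2,\sigma_3$ be the simple reflections of the factor $\GL_4$ of $L$, so that $x=\sigma_2\sigma_1\sigma_3\sigma_2$. On this factor, $F=b_L(\sigma_1,\cdot)\,b_L(\sigma_2,\cdot)^{m+1}\,b_L(\sigma_3,\cdot)$. By the Chevalley formula, the nonzero terms of \eqref{e.main} are $2^m$, $2^m$ and $4^m-2^m$, for $u=\sigma_2\sigma_1\sigma_3$, $\sigma_1\sigma_3\sigma_2$ and $x$. We also note that products of commuting reflections were known to have nonreduced degenerations of another kind, namely diagonal Gr\"obner degenerations of matrix Schubert varieties; see \cite{KW}.
\end{Rem}

\subsubsection{Proof of Theorem \ref{t.hilbert}}

For any $r$, the variety $\cN_{w,v_{r,n}}$ lies in the affine space of matrices
\begin{equation}\label{e.matrix}
\begin{pmatrix}C&p&1_r\\ q&1_{n-2r}&0\\ 1_r&0&0\end{pmatrix}.
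\end{equation}
Here $C$ is an $r\times r$ matrix, $p$ has columns $p_j$, and $q$ has rows $q_j$, for $r<j\le n-r$. Let $\Lambda$ be the polynomial ring in the entries of $p$ and $q$, and let $\Delta_k$ be the upper left $k\times k$ minor of \eqref{e.matrix}. Suppose that $w$ is a product of distinct $s_k$, no two with consecutive indices. Then the ideal of $X^w$ is generated by the corresponding $\Delta_k$, since these are its essential minors \cite{Ful92}. Taking a Schur complement gives
\begin{equation}\label{e.schur}
\Delta_k=\det\Bigl(C-\sum_{j\le k}p_jq_j\Bigr)\qquad(r\le k\le n-r).
\end{equation}

Now let $r=2$. Then $\Delta_1=C_{11}$ and $\Delta_{n-1}=\pm(C-pq)_{22}$. Define $2\times2$ matrices
\[
M_0=-p_3q_3,\qquad M_{m+1}=-p_{n-2}q_{n-2},
\]
\[
M_i=-p_{2i+2}q_{2i+2}-p_{2i+3}q_{2i+3}\qquad(1\le i\le m).
\]
Use $\Delta_1$ and $\Delta_{n-1}$ to eliminate $C_{11}$ and $C_{22}$, and replace the coordinates $C_{12},C_{21}$ by $z=(C+M_0)_{12}$ and $z'=(C+M_0)_{21}$. For $0\le i\le m$ we then have
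\[
C+M_0+\dots+M_i=\begin{pmatrix}a_i&z+\mu_i\\ z'+\nu_i&d_i\end{pmatrix},
\]
where
\begin{gather*}
a_i=\sum_{j\le i}(M_j)_{11},\qquad d_i=-\sum_{j>i}(M_j)_{22},\\
\mu_i=\sum_{1\le j\le i}(M_j)_{12},\qquad \nu_i=\sum_{1\le j\le i}(M_j)_{21}.
\end{gather*}
Put $e_0=a_0d_0$, and $e_i=a_id_i-a_0d_0-\mu_i\nu_i$ for $1\le i\le m$. Then $\cN_{w,v}$ is defined in $\spec\Lambda[z,z']$ by
\begin{equation}\label{e.model}
zz'=e_0,\qquad \nu_iz+\mu_iz'=e_i\quad(1\le i\le m).
\end{equation}

\begin{Lem}\label{l.free}
The $3m+1$ elements $\mu_1,\dots,\mu_m$, $\nu_1,\dots,\nu_m$, $e_0,\dots,e_m$ form a regular sequence in $\Lambda$.
\end{Lem}

\begin{proof}
They are homogeneous, so it suffices to show that their zero set has codimension at least $3m+1$. Consider the map
\[
\bigl((M_0)_{11},M_1,\dots,M_m,(M_{m+1})_{22}\bigr):\spec\Lambda\to\C^{4m+2}.
\]
Its $m+2$ components involve disjoint sets of variables. The first and the last have fibers of constant dimension. The fibers of multiplication of two $2\times2$ matrices have dimension $4$, except for the fiber over $0$, which has dimension $5$. So over a point where exactly $k$ of $M_1,\dots,M_m$ vanish, the fiber dimension exceeds the generic one by $k$.

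The $a_i,d_i$ $(0\le i\le m)$ and $\mu_i,\nu_i$ $(1\le i\le m)$ are linear coordinates on $\C^{4m+2}$. The zero set in question is the preimage of a union of linear spaces of codimension $3m+1$. Each is given by $\mu=\nu=0$ and the vanishing of one of $a_i,d_i$ for each $i$. On such a space, $M_i=0$ means that $(a_i,d_i)=(a_{i-1},d_{i-1})$. This determines the free coordinate of index $i$ from that of index $i-1$. Hence $k$ such conditions define a subspace of codimension at least $k$, which proves the lemma.
\end{proof}

By Lemma \ref{l.free}, these elements generate a polynomial ring $D$, over which $\Lambda$ is a free graded module. Let $R$ be the quotient of $D[z,z']$ by the relations \eqref{e.model}. Then $R=\C[z,z',\mu,\nu]$ is a polynomial ring, and the coordinate ring of $\cN_{w,v}$ is $R\otimes_D\Lambda$. Grade these rings by level: the variables of $\Lambda$ have level $1$; the elements $z,z',\mu_i,\nu_i$ have level $2$; and the $e_i$ have level $4$. We write $H$ for Hilbert series in this grading, and put $\tau=t^2$.

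Let $R_{\le j}$ be the $D$-submodule of $R$ generated by the monomials of degree at most $j$ in $z,z'$. Put $\bar R_j=R_{\le j}/R_{\le j-1}$ and $\bar R=\bigoplus_j\bar R_j$. A monomial of $\Lambda[z,z']$ of level $\ell$, and of degree $j$ in $z,z'$, has total degree $\ell-j$. So the lowest form of a homogeneous polynomial is its part of highest degree in $z,z'$. Since $\Lambda$ is flat over $D$, the ring of the tangent cone is therefore $\bar R\otimes_D\Lambda$. As $\dim\cN_{w,v}=\dim\Lambda+1-m$, we get
\begin{equation}\label{e.h}
h(t)=\frac{(1-t)^{1-m}}{H_D}\sum_{j\ge0}t^{-j}H_{\bar R_j}
=\frac{(1-t)^{1-m}}{H_D}\Bigl(H_R+\sum_{j\ge1}(t^{-j}-1)H_{\bar R_j}\Bigr).
\end{equation}

In $\bar R$ we have $zz'=0$ and $\nu_iz=-\mu_iz'$. Let $\zeta_i\in\bar R_1$ be the class of $\nu_iz$, and let $K\subset\bar R_1$ be the $D$-submodule generated by $\zeta_1,\dots,\zeta_m$.

\begin{Lem}\label{l.pieces}
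For $j\ge1$ there is a surjection $\bar R_j\to z^jD/(\nu)\oplus z'^jD/(\mu)$. Its kernel is $K$ if $j=1$, and $0$ if $j\ge2$.
\end{Lem}

\begin{proof}
Define a homomorphism $R\to\C[\mu,e_0,\dots,e_m][z^{\pm1}]$ which fixes $z$ and the $\mu_i$ by
\[
z'\mapsto e_0z^{-1},\qquad\nu_i\mapsto e_iz^{-1}-\mu_ie_0z^{-2}.
\]
It sends each $e_i$ to $e_i$, and sends $R_{\le j}$ to elements of degree at most $j$ in $z$. So it induces a map of $D$-algebras $\bar R\to(D/(\nu))[z]$ with $z\mapsto z$ and $z'\mapsto0$. This map and the symmetric one give the surjection. The module $\bar R_j$ is generated by $z^j$ and $z'^j$, so the kernel is generated by the elements $\nu_iz^j$ and $\mu_iz'^j$. For $j=1$ these are the $\pm\zeta_i$. For $j\ge2$ they vanish, since $\nu_iz^2=-\mu_izz'=0$ and likewise $\mu_iz'^2=0$.
\end{proof}

\begin{Lem}\label{l.K}
$H_K/H_D=\tau^2(1-\tau)^{2m-2}\bigl((m-1)(1+\tau)^m+1\bigr)$.
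\end{Lem}

\begin{proof}
For $1\le i,j\le m$ we have
\begin{equation}\label{e.swap}
\mu_i\zeta_j=\mu_j\zeta_i,\qquad\nu_i\zeta_j=\nu_j\zeta_i,\qquad e_i\zeta_j=e_j\zeta_i.
\end{equation}
The first two relations follow from $\zeta_i=\nu_iz=-\mu_iz'$. The third holds because in $R$,
\[
e_i\nu_jz-e_j\nu_iz=(\mu_i\nu_j-\mu_j\nu_i)e_0\in R_{\le0}.
\]

Let $D'=\C[\lambda_1,\dots,\lambda_m,U,V,Y,e_0]$. Define $\pi:D\to D'$ by fixing $e_0$ and sending $(\mu_i,\nu_i,e_i)$ to $\lambda_i(U,V,Y)$. We claim that $\zeta_i\mapsto\lambda_i$ defines a $D$-linear map $K\to D'$. Suppose that $\sum_ic_i\nu_iz=c_0$ in $R$, with all $c_i\in D$. At a general point of $\spec D'$, the equations $zz'=e_0$ and $Vz+Uz'=Y$ have two solutions, with different values of $z$. They give two points of $\spec R$ over the same point of $\spec D$. Evaluating the relation at both and subtracting gives $\sum_i\pi(c_i)\lambda_i=0$. This proves the claim.

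The module $K$ is spanned by the products of a monomial of $D$ with a $\zeta_i$, and each product maps to a monomial of $D'$. By \eqref{e.swap}, the indices in $\{1,\dots,m\}$ occurring in such a product can be permuted arbitrarily among its factors. So two products with the same image are equal, and the map is injective. Its image is spanned by the monomials which, for some $k\ge0$, have degree $k+1$ in the $\lambda_i$ and degree $k$ in $U,V,Y$. Hence
\[
H_K=\frac{\tau^2}{1-\tau^2}\sum_{k\ge0}\binom{k+m}{m-1}\sum_{i=0}^k(k-i+1)\,\tau^{k+i}.
\]
The inner sum is $(k+1)\tau^k/(1-\tau)-(\tau^{k+1}-\tau^{2k+2})/(1-\tau)^2$. The binomial series now gives
\[
H_K=\frac{\tau^2}{1-\tau^2}\left(\frac{m-1}{(1-\tau)^{m+2}}+\frac1{(1-\tau)^2(1-\tau^2)^m}\right).
\]
Since $1/H_D=(1-\tau)^{2m}(1-\tau^2)^{m+1}$, the lemma follows.
\end{proof}

We have $H_R/H_D=(1-\tau)^{m-1}(1+\tau)^{m+1}$. By Lemma \ref{l.pieces},
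\begin{align*}
\sum_{j\ge1}(t^{-j}-1)\frac{H_{\bar R_j}}{H_D}
&=2(1-\tau)^m\sum_{j\ge1}(t^j-\tau^j)+(t^{-1}-1)\frac{H_K}{H_D}\\
&=2t(1-\tau)^{m-1}+(t^{-1}-1)\frac{H_K}{H_D}.
\end{align*}
Substituting this and Lemma \ref{l.K} into \eqref{e.h} gives the formula for $h(t)$. Finally, $\zeta_1\ne0$ by the proof of Lemma \ref{l.K}, while $\zeta_1^2=-\mu_1\nu_1zz'=0$. Since $\Lambda$ is free over $D$, the element $\zeta_1$ remains nonzero in $\bar R\otimes_D\Lambda$. So the tangent cone is not reduced. \qed

\subsection{Equations of tangent cones}\label{ss.degree}

Yong conjectured that the largest Castelnuovo--Mumford regularity of a tangent cone of a Schubert variety in $\GL_n/B$ is of order $n^2$ \cite[Conjectures 1.3 and 5.5]{Yon22}. Let $\delta_r$ be the degree of $\Grass(r,2r)$ in its Pl\"ucker embedding. By the hook length formula,
\[
\delta_r\ge\frac{(r^2)!}{(2r)^{r^2}}\ge\Bigl(\frac r{6}\Bigr)^{r^2}.
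\]

\begin{Thm}\label{t.degree}
Let $r\ge2$ and $n=r^3+2r$. Let $w=s_rs_{2r}s_{3r}\cdots s_{n-r}$ and $v=v_{r,n}$. The ideal of the tangent cone of $X^w$ at $v$ has a minimal generator of degree at least $r\delta_r$. Consequently, the regularity of tangent cones of Schubert varieties in $\GL_n/B$ is not bounded by any polynomial in $n$.
\end{Thm}

\begin{proof}
Cut the matrices $p$ and $q$ of \eqref{e.matrix} into $r\times r$ blocks $P_j$ and $Q_j$, $1\le j\le r^2$. Put $M_i=-\sum_{j\le i}P_jQ_j$, so that $M_0=0$. By \eqref{e.schur}, the ideal $I\subset\Lambda[C]$ of $\cN_{w,v}$ is generated by the polynomials $\det(C+M_i)$, $0\le i\le r^2$. Its codimension is $r^2+1$, while $C$ has only $r^2$ entries. So $\cN_{w,v}$ does not dominate $\spec\Lambda$, and $I\cap\Lambda\ne0$.

Let $J$ be the ideal of the tangent cone. As before, the lowest form of a polynomial which is homogeneous for the level grading is its part of highest degree in $C$. Thus $J$ is graded by the degree in $C$, and $J\cap\Lambda=I\cap\Lambda$. A nonzero element of $J\cap\Lambda$ of least degree is therefore a minimal generator of $J$. It remains to show that every nonzero $f\in I\cap\Lambda$ has degree at least $r\delta_r$.

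Fix general invertible values of the $Q_j$. After a linear change of variables, $f$ becomes a nonzero polynomial in $M_1,\dots,M_{r^2}$. Now fix general values of $M_1,\dots,M_{r^2-1}$, so that $f$ becomes a nonzero polynomial in $M=M_{r^2}$.

View $C$, by its graph, as a point of the big cell of $\Grass(r,2r)$. The equation $\det(C+M_i)=0$ defines the Schubert divisor of subspaces meeting the graph of $-M_i$. After translating $C$ by a general matrix, the $r^2$ divisors with $0\le i<r^2$ are general translates of one Schubert divisor. By Kleiman's transversality theorem \cite{Kle74}, they meet in $\delta_r$ distinct points, all in the big cell. Thus the first $r^2$ equations have distinct solutions $C_1,\dots,C_{\delta_r}$.

The polynomial $f(M)$ vanishes on each hypersurface $\det(C_k+M)=0$. These hypersurfaces are irreducible of degree $r$. They are distinct, because $-C_k$ is the only point of multiplicity $r$ on the $k$-th one. Hence $\deg f\ge r\delta_r$.
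\end{proof}

\end{document}
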